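\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\A}{{\mathcal A}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\MM}{{\mathfrak M}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\HH}{{\mathbf H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\Gm}{{\mathbb G}_{\rm m}}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\RH}{{\rm RHom}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Res}{\mathop{\rm Res}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\wt}{\widetilde}
\newcommand{\Proof}{\medskip\noindent{\bf Proof:} }
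\newcommand{\EndProof}{\hfill$\Box$\medskip}

\begin{document}
\begin{center}
{\Large\bf The diagonal of a moduli stack of semistable sheaves\\
on a symplectic surface}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Let $S$ be a complex K3 or abelian surface, $H$ an ample line bundle, and $v$ a
Mukai vector. Markman proved that the diagonal of the moduli space of
$H$-stable sheaves of class $v$ is a Chern class of the relative Ext complex
(\cite{M1} Theorem 1). We extend this formula to the stack of all
{\em semistable} sheaves, for every $v$ and every $H$, and in rational Chow
groups (Theorem \ref{thm-diagonal}). The stack is in general singular and not
separated, so its diagonal has no cycle class in the usual sense. We show that
Markman's Chern class, capped with the virtual class, is nevertheless the
kernel of the identity operator. It follows that the cohomology ring of the
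stack, modulo the annihilator of the virtual class, is generated by the
universal classes and satisfies Poincar\'e duality.

In Section \ref{sec-generators} we treat the cycles which are not multiples of
the virtual class: {\em The Chow groups and the Borel--Moore homology of the
stack are spanned by Hall products of tautological classes.}

In Section \ref{sec-bps} we identify the tautological classes with the
affinized BPS cohomology, again for all $v$ and $H$.

Formulas for the diagonal of a moduli space of sheaves go back to
Ellingsrud--Str{\o}mme \cite{ES} and Beauville \cite{Be}. For smooth moduli
spaces, Markman's theorem has been refined to integral cohomology \cite{M2},
and applied to Chow groups and motives of moduli of stable complexes
\cite{MZ,Bu}. The closest result in the presence of strictly semistable
sheaves is due to Davison, Hennecart, Kinjo, Schiffmann and Vasserot
\cite{DHKSV}. They show, for {\em one-dimensional} sheaves, that the affinized
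BPS cohomology is the space of tautological classes, and they expect their
results to extend to all Mukai vectors. Their proof uses Hecke operators to
reduce to Markman's theorem. Zero-dimensional sheaves are studied in
\cite{MMSV}. Davison and Hennecart prove the analogous statement for
preprojective algebras, and raise the question for other $2$-Calabi--Yau
categories \cite{DH}. These are generation theorems in homology. Here we
generalize the formula for the diagonal itself, and generation in every rank
is a consequence. We do not use the stable case.

The proof is by localization on a master space. That method, with the pairs of
Joyce and Song \cite{JS}, is taken from Mochizuki \cite{Mo} and Joyce \cite{J}.
Our integral over the stack is modelled on Joyce's invariants. The principle
that decomposable sheaves do not contribute to a reduced virtual class is also
known \cite{TT,J,OP}. The new ingredient is a master space of homomorphisms
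between two moving semistable sheaves, together with its obstruction theory
(Claim \ref{claim-perfect}).

\section{The virtual diagonal as a Chern class}
\label{sec-diagonal}

Chow groups and (co)homology have rational coefficients. For quotient stacks,
$A_*$ and the operational ring $A^*$ are those of \cite{EG}. Given families
$E,F$ on $S$, we write $\RH(E,F)$ for the relative Ext complex on their base.

Let $\MM=\MM_v$ be the stack of Gieseker $H$-semistable sheaves with Mukai
vector $v\neq0$, and let $M_v$ be its projective moduli space. The sheaves may
have dimension $0$, $1$ or $2$. Set $m:=2-\chi(v,v)$. Denote by $\A$ the abelian
category of semistable sheaves with the same reduced Hilbert polynomial as $v$.
Let $\E$ be the universal sheaf. Fix $n\gg0$ and set
\[
V:=\RH(H^{-n},\E),\qquad N:={\rm rank}\,V,\qquad u:=c_1(V)/N.
\]
Then $\MM=[Q/GL_N]$, with $Q$ open in a Quot scheme. Set $\M:=[Q/PGL_N]$. If
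all semistable sheaves of class $v$ are stable, then $\M=M_v$. As $GL_N$ is
isogenous to $PGL_N\times\Gm$, we have $A_*(B\times\MM)=A_*(B\times\M)[u]$ for
any scheme $B$, and the {\em normalized} Chern character $ch(\E)e^{-u}$ descends
to $\M\times S$.

Let us recall the reduced virtual class \cite{STV}. The derived Picard stack of
$S$ is the product of its truncation with ${\rm Spec}(\CC\oplus\CC[1])$. The
determinant thus maps the derived enhancement of $\MM$ to the latter factor.
Its derivative on obstruction spaces is the trace
$\Ext^2(E,E)\to H^2(\OO_S)$, which is surjective by Serre duality. The fiber
$\MM^{red}$ of this map is therefore a quasi-smooth enhancement of $\MM$. Its
obstruction space is the kernel $\Ext^2(E,E)_0$ of the trace, and its tangent
complex has class $\OO-\RH(E,E)$. Scalar automorphisms act trivially on this
complex, so the virtual class $[\MM]$ is the pullback of a class
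$[\M]\in A_m(\M)$.

Below, $B$ is a quasi-projective scheme of parameters. Let $T$ be the
quasi-projective scheme of sheaves $E\in\MM$ together with $k$ vectors spanning
$V_E$. It is open in a vector bundle over $\MM$. The pullback
$A_*(B\times\MM)\to A_*(B\times T)$ is surjective, and it is bijective in any
given degree when $k$ is large. Hence statements proved for all $B$ remain
valid if we allow moduli stacks as factors of $B$.

We say that a homomorphism $G\to F$, with $F\in\A$, {\em generates} $F$, if its
image lies in no proper subobject of $F$ in $\A$. Let $P$ be the projective
scheme of sheaves $F\in\MM$ with a generating homomorphism $H^{-n}\to F$
\cite{JS}. The forgetful map $\rho:P\to\M$ is smooth of relative dimension
$N-1$. Let $h$ be the pullback of $u$ to $P$, and define
\begin{equation}
\label{eq-integral}
\int\ :\ A_*(B\times\M)\to A_*(B),\qquad
\int x:=pr_{B*}(h^{N-1}\cap\rho^*x).
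\end{equation}
When $\M=M_v$, the map $\rho$ is a $\PP^{N-1}$-fibration and (\ref{eq-integral})
is the usual push-forward.

Denote by $E$ and $F$ the universal sheaves of the two factors of
$\MM\times\MM$. Let $c_i=c_i(E,F)\in A^i(\M\times\M)$ be the Chern classes of
$-\RH(E,F)$, computed from the normalized Chern characters. Set
\[
\delta:=c_m\cap([\M]\times[\M]),
\]
and let $\Delta:\M\to\M\times\M$ be the diagonal morphism.

\begin{thm}
\label{thm-diagonal}
Let $v$ and $H$ be arbitrary, $b\in A_*(B)$, and
$\alpha\in A^*(B\times\M\times\M)$.
\begin{enumerate}
\item
\label{item-reproduce}
The class $\delta$ represents the diagonal: integrating over the last factor, we
have
\[
\int\alpha\cap(b\times\delta)\ =\ \Delta^*\alpha\cap(b\times[\M]).
\]
\item
\label{item-support}
If $\Delta^*\alpha=0$, then $\alpha\cap(b\times\delta)=0$.
\item
\label{item-vanish}
The class $c_i\cap([\M]\times[\M])$ vanishes for $i=m-1$ and for all $i>m$.
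\end{enumerate}
Parts \ref{item-reproduce} and \ref{item-support} hold also in Borel--Moore
homology, for every $\alpha\in H^*(B\times\M\times\M)$.
\end{thm}

Set $R_v:=H^*(\M)\cap[\M]\subset H_*^{BM}(\M)$. We regard it as a quotient ring
of $H^*(\M)$.

\begin{cor}
\label{cor-ring}
\begin{enumerate}
\item
The K\"unneth factors of the normalized Chern character of $\E$ generate $R_v$.
\item
The ring $R_v$ is finite dimensional, and $\int\alpha\beta\cap[\M]$ is a perfect
pairing on it.
\item
The space $R_v$ is the realization of a direct summand of a finite sum of Tate
twists of the Chow motives of powers of $S$.
\end{enumerate}
\end{cor}

\Proof
By Grothendieck--Riemann--Roch, the cohomology class of $c_m$ is a finite sum
$\sum\alpha_j\otimes\beta_j$ of products of polynomials in the K\"unneth
factors. For any $\alpha\in H^*(\M)$, the Theorem gives
\[
\alpha\cap[\M]=\sum_j\Big(\int\beta_j\alpha\cap[\M]\Big)\,\alpha_j\cap[\M].
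\]
The first two parts follow.

For the third we argue as in \cite{Bu}. In the Chow ring, $c_m$ is the integral
of a product $a(E)a'(F)$ over a finite disjoint union $X$ of powers of $S$, where
$a,a'\in A^*(X\times\M)$ are homogeneous on each component. Consider the maps
\[
z\mapsto pr_*\big(a\cap(z\times[\M])\big),\qquad
x\mapsto\int a'\cap([X]\times x)
\]
from $A_*(B\times X)$ to $A_*(B\times\M)$ and back. By the Theorem, their
composition is the identity on the image of the first map. Hence the
correspondence $\int a\,a'\cap([X\times X]\times[\M])$ is idempotent. In
cohomology the first map has image $R_v$, and the same argument identifies
$R_v$ with the image of this idempotent.
\EndProof

\begin{rem}
{\rm
\begin{enumerate}
\item
If $\M=M_v$, take $B=\M$, $b=[\M]$, and let $\alpha$ be the diagonal of the
first and last factors. We get $\delta=[\Delta]$. With part \ref{item-vanish},
this recovers parts 1 and 2 of \cite{M1} Theorem 1 for complete moduli spaces,
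with rational coefficients.
\item
Twisting $E$ or $F$ by a rational divisor class on its base changes $c_m$ by a
multiple of $c_{m-1}$ and does not change $c_{m-1}$, because $-\RH(E,F)$ has rank
$m-2$. So $\delta$ does not depend on the normalization. The integrals in the
Theorem do not depend on $n$ (Claim \ref{claim-integral}).
\end{enumerate}
}
\end{rem}

\begin{example}
{\rm
Let $v$ be the class of a sheaf of length $d$. We may take $n=0$, so that $m=2$,
$N=d$ and $P=S^{[d]}$. The class $\rho^*[\M]=c_{d-1}(V^\vee)$ is $1/d$ times the
locus of subschemes supported at one point \cite{Le}. For a fixed $E$, the class
$c_2$ restricts to this locus as $d^2$ times the pullback of a point of $S$. Part
\ref{item-reproduce}, with $\alpha=1$, thus says that the punctual Hilbert scheme
has degree $d^{d-2}$ with respect to $\det V$. This agrees with \cite{Ha}.
}
\end{example}

We will use three standard facts about the virtual class of a quasi-projective
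scheme $Y$ with a perfect obstruction theory.
\begin{enumerate}
\item[(V1)]
It depends only on $Y$ and on the K-theory class of the virtual tangent complex
\cite{Si}.
\item[(V2)]
It vanishes if the obstruction sheaf surjects onto $\OO_Y$ \cite{KL}.
\item[(V3)]
Let $\Gm$ act on $Y$, on an ample line bundle, and on the obstruction theory.
Let $\bt$ be the standard character and $t=c_1(\bt)$. After inverting $t$, an
equivariant class $y$ is the push-forward of a unique class
$y_{fix}\in A_*(Y^{\Gm})[t^{\pm1}]$ \cite{EG}. For the virtual class,
$y_{fix}=[Y^{\Gm}]^{vir}/e(\nu)$, where $\nu$ is the moving part of the tangent
complex \cite{GP}.
\end{enumerate}
Virtual pullbacks commute with proper push-forward \cite{Man}, and every cycle
is a combination of push-forwards of fundamental classes of smooth varieties.
So (V1) holds also for the virtual pullback $a^!$ along a morphism $a$ of
quasi-projective schemes, and (V3) gives
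\begin{equation}
\label{eq-relative-GP}
(a^!y)_{fix}=a_{fix}^!(y_{fix})/e(\nu_a).
\end{equation}
Here $\nu_a$ is the moving part of the relative tangent complex, and
$a^!_{fix}$ is defined by its fixed part. We write $\Res_t$ for the coefficient of
$t^{-1}$ in an expansion in decreasing powers of $t$.

\Proof (of Theorem \ref{thm-diagonal})
We construct a master space with a $\Gm$-action. One fixed component will
contribute the diagonal, another the Chern classes $c_i$, and the rest nothing.

A {\em framing} is a vector bundle $W$ on $B\times S$, such that
$\Hom(W_b,F)\neq0$ and $\Ext^{>0}(W_b,F)=0$ for all points $b$ and all non-zero
$F\in\A$ of multiplicity at most that of $v$. These $F$ form a bounded family, so
any sufficiently negative twist of a non-zero vector bundle is a framing. Until the last
step of the proof we replace $H^{-n}$ by an arbitrary framing $W$ in the
definitions of $V,N,u,P,h,c_i$ and $\int$. The scheme $T$ is unchanged. Let
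$\bar a_1,\dots,\bar a_N$ be the Chern roots of $V$, each diminished by $u$, and set
\[
q(z):=\prod_j(z+\bar a_j)\ \in\ A^*(B\times\M)[z].
\]
The coefficient of $z^{N-1}$ is zero. A subscript, as in $V_E$, $u_F$, or $q_F$,
indicates the sheaf to which a construction is applied.

Let $G$ be a flat family of sheaves on $S$ over a quasi-projective $B$-scheme
$B'$. Denote by $P(G,v)$ the moduli space of generating homomorphisms $G_b\to F$,
$F\in\MM_v$. It is a projective scheme over $B'$. Indeed, all homomorphisms form
a scheme affine over $B'\times Q$, whose affine quotient by the general linear
group is $B'\times M_v$. A one-parameter subgroup has a limit when it defines a
filtration of $F$ in $\A$ whose part of non-negative weight contains the image of
$G_b$. By King's criterion \cite{Ki} for the determinant character, the
semistable points are the generating homomorphisms, and they are stable. Their
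stabilizers are trivial, since the subsheaf fixed by an automorphism of $F$
belongs to $\A$.

The master space $Z(G)$ parametrizes a point $b\in B'$ and the data
\[
F\in\MM,\qquad \mbox{a line }\lambda\subset V_F,\qquad \sigma\in\lambda,\qquad
\varphi:G_b\to F,
\]
such that $(\varphi,\sigma):G_b\oplus W_b\to F$ generates $F$. It is closed in the
bundle $\PP(V)$ of lines over $P(G\oplus W,v)$, hence projective over $B'$. Let $\Gm$
rescale $\sigma$, so that $\sigma$ is an invariant section of $\lambda\bt^{-1}$.
Over the fixed locus $F$ splits as $F_1\oplus F_2\bt$, where $\varphi$ generates
$F_1$ and $\sigma$ generates $F_2$. The fixed locus is thus a disjoint union of
subschemes $Z_c$, indexed by the Mukai vectors $c=(v_1,v_2)$ of $F_1$ and $F_2$:
\[
\begin{array}{lcll}
Z_{(v,0)}&=&\PP(V)\ \mbox{over}\ P(G,v),&\mbox{where }\sigma=0,\\
Z_{(0,v)}&=&B'\times_BP(W,v),&\mbox{where }\varphi=0\mbox{ and }\lambda=\bt,\\
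Z_{(v_1,v_2)}&=&P(G,v_1)\times_BP(W,v_2),&\mbox{where }v_1,v_2\neq0
\mbox{ and }\lambda=\bt.
\end{array}
\]
We call the last ones {\em mixed}. Set $\MM_c:=\MM_{v_1}\times\MM_{v_2}$, and define
equivariant classes $\xi:=c_1(\lambda^\vee)$ and $\eta:=u_F+\xi$. On $Z_{(0,v)}$ we
have $u_F=h+t$ and $\eta=h$.

First take for $G$ a second framing $\wt W$, with $B'=B$. Then $\wt Z:=Z(\wt W)$ is
open in the vector bundle $\wt V\oplus\lambda$ over the projective bundle $\PP(V)$ on
$B\times\MM$. So the map $g:\wt Z\to B\times\MM$ is smooth. Call a class
$x\in A_*(B\times\MM)$ {\em primitive}, if the component $(g^*x)_c$ of
$(g^*x)_{fix}$ vanishes for all mixed $c$ and all framings $W$ and $\wt W$. This
property is preserved by cap product with operational classes, and by proper
push-forward in $B$.

\begin{claim}
\label{claim-primitive}
The class $b\times[\MM]$ is primitive.
\end{claim}

\Proof
We may assume that $B$ is smooth and $b=[B]$. The pullback to $\wt Z$ is then a
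virtual class with obstruction space $\Ext^2(F,F)_0$. On a mixed component, the
fixed part of this space is the kernel of the sum of the traces on
$\Ext^2(F_1,F_1)\oplus\Ext^2(F_2,F_2)$. Both traces are surjective, so the first
is surjective on the kernel. Apply (V3) and (V2).
\EndProof

\begin{claim}
\label{claim-integral}
Let $x=\beta\cap(b\times[\M])$, with $\beta\in A^*(B\times\M)$. Then $\int x$ does
not depend on the framing. For every polynomial $\theta$ with coefficients in
$A^*(B\times\M)$, we have
\[
pr_{B*}\big(\theta(h)\cap\rho^*x\big)=\int\Res_z\frac{\theta(z)}{q(z)}\cap x.
\]
\end{claim}

\Proof
Push $\eta^j\wt u_F^{\wt N-1}\cap g^*x$ forward from $\wt Z$ to $B$. The result is a
polynomial in $t$, so the residues of the contributions of the fixed components
add up to zero. The mixed ones do not contribute. The normal bundle of
$\wt Z_{(0,v)}$ is $\wt V_F$, with Euler class $\wt q(\wt u_F)$. This component has
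residue $pr_{B*}(h^j\cap\rho^*x)$. The normal bundle of $\wt Z_{(v,0)}$ has Euler class
$-(t+\xi)$, and this component is a $\PP^{N-1}$-bundle over $P(\wt W,v)$. Its residue
is zero if $j<N-1$. If $j=N-1$, it is minus the integral of $x$ defined by $\wt W$.

This proves the independence, and also the formula when $\deg\theta<N$. Finally
$q(h)=c_N(V)=0$ on $P(W,v)$, since $V$ has a nowhere vanishing section there.
\EndProof

Next take $B'=B\times T$, and let $G=E$ be the universal sheaf over $T$. Set
$Z:=Z(E)$, and let $f:Z\to B\times\MM$ be the map given by $F$. The complex
$\RH(E,F)$ has three terms, and does not provide a perfect obstruction theory
for $\varphi$. The line $\lambda$ allows us to correct it.

\begin{claim}
\label{claim-perfect}
The morphism $f$ has an equivariant perfect relative obstruction theory, with
virtual tangent class
\begin{equation}
\label{eq-tangent}
T_f=T_{T/\MM}+\RH(E,F)-\RH(E,E)+V_F\lambda^\vee-V_E^\vee\lambda+\lambda\bt^{-1}.
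\end{equation}
\end{claim}

\Proof
Let $C$ be the cone of the evaluation $W\otimes\lambda\to F$, over the projective
bundle $\PP(V_F)$ on $B\times\MM$. Let $T^{red}$ be the enhancement of $T$ which is
open in a vector bundle over $\MM^{red}$. On $T^{red}\times\PP(V_F)$ consider the
perfect complex $K:=\RH(E,C)$. Serre duality gives a triangle
\[
\RH(E,F)\longrightarrow K\longrightarrow V_E^\vee\lambda[-1].
\]
So $K$ has amplitude $[0,2]$, and its zero-th cohomology is $\Hom(E,F)$ after every
base change to an ordinary scheme. Thus $Z$ is the truncation of an open subset
of the derived total space of $K\oplus\lambda\bt^{-1}$. The tangent complex of this
total space, relative to $B\times\MM$, has class (\ref{eq-tangent}) and amplitude
$[0,2]$ along $Z$. We must show that its second cohomology vanishes at each point.

That cohomology is the cokernel of the composition with $\varphi$,
\[
\Ext^2(E,E)_0\longrightarrow\Ext^2(E,C).
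\]
The Serre dual of the cokernel is the space of homomorphisms $\psi:F\to E$ such that
\[
\psi(\lambda)=0\qquad\mbox{and}\qquad\psi\varphi\in\CC\cdot id_E.
\]
If $\psi\varphi\neq0$, then $\psi$ is surjective. It is then an isomorphism, as $E$
and $F$ have the same Hilbert polynomial. This contradicts $\psi(\lambda)=0$. So
$\psi\varphi=0$. Now $\ker\psi$ belongs to $\A$ and contains the images of $\varphi$
and $\sigma$. Hence $\psi=0$.
\EndProof

We now localize $f^!x$, for an arbitrary $x\in A_*(B\times\MM)$. Take
$\wt W:=(H^{-n})^{\oplus k}$, so that $\wt W$ surjects onto $E$ over $T$. Let $g_c$ and
$f_c$ be the maps from $\wt Z_c$ and $Z_c$ to $B\times\MM_c$ given by $(F_1,F_2)$.
Choose classes $x_c\in A_*(B\times\MM_c)[t^{\pm1}]$ satisfying
\[
(g^*x)_c=g_c^*x_c/e(\nu_g).
\]
This is possible for mixed $c$, because $\wt Z_c$ is open in a vector bundle over
$B\times\MM_c$. If $x$ is primitive, we choose these $x_c$ to be zero. The other two
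components are regularly embedded and smooth over $B\times\MM$. We take
$x_{(v,0)}=x$, and obtain $x_{(0,v)}$ from $x$ by the substitution $u\mapsto u+t$.

\begin{claim}
\label{claim-localize}
We have $(f^!x)_c=f_c^!x_c/e(\nu_f)$, where $f_c^!$ is defined by the fixed part of the
obstruction theory.
\end{claim}

\Proof
The fiber product $Y:=Z\times_{B\times\MM}\wt Z$ is affine over $Z\times_B\wt Z$, hence
quasi-projective. The projection $p_1:Y\to Z$ is smooth, and $p_2:Y\to\wt Z$ inherits
the obstruction theory of $f$. Composing $\varphi$ with $\wt W\to E$ defines an
equivariant section $s$ of $p_1$. Thus
\[
f^!x=s^!p_1^*f^!x=s^!p_2^!g^*x.
\]
The fixed locus of $Y$ is the union of the schemes $Z_c\times_{B\times\MM_c}\wt Z_c$, so
likewise $f_c^!=s_{fix}^!\,p_{2,fix}^!\,g_c^*$. Apply (\ref{eq-relative-GP}) to $p_2$ and
to $s$, noting that $\nu_{p_2}=\nu_f$ and $\nu_s=-\nu_g$.
\EndProof

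The two unmixed terms can be read off from (\ref{eq-tangent}) and (V1). Denote by
$[T]$ and $x_T$ the pullbacks of $[\MM]$ and $x$ to $T$ and $B\times T$.

On $Z_{(v,0)}$ the map $\varphi$ is surjective, hence an isomorphism. So this component
is the projective bundle $\pi:\PP(V_E)\to B\times T$. The moving part of $T_f$ is
$\lambda\bt^{-1}$, and the fixed part is $T_{T/\MM}+T_\pi-T_\pi^\vee$. Since
$c_{N-1}(T_\pi)$ is the derivative $q_E'(\eta)$, we get
\begin{equation}
\label{eq-diagonal-term}
(f^!x)_{(v,0)}=(-1)^N\,\frac{q_E'(\eta)}{t+\xi}\cap\pi^*x_T.
\end{equation}
On $Z_{(0,v)}=T\times P(W,v)$ the moving part is $\RH(E,F)-V_E^\vee\lambda$. The fixed
part is the sum of the tangent classes of $T^{red}$ and of the smooth map $g_{(0,v)}$.
Set $\zeta:=u_F-u_E$. It restricts to zero on $Z_{(v,0)}$, and to $t+h-u_E$ on
$Z_{(0,v)}$. We get
\begin{equation}
\label{eq-chern-term}
(f^!x)_{(0,v)}=(-1)^N\,q_E(h-\zeta)\sum_{j\geq0}c_j\,\zeta^{m-2-j}
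\cap\big([T]\times g_{(0,v)}^*x_{(0,v)}\big).
\end{equation}

\medskip
Proof of part \ref{item-reproduce}:
Let $x=b\times[\MM]$. The mixed terms vanish, by Claims \ref{claim-primitive} and
\ref{claim-localize}. For $i,j\geq0$, the push-forward of
$\alpha\,\zeta^i\eta^j\cap f^!x$ to $B\times T$ has residue zero. In
(\ref{eq-chern-term}) the residue in $t$ equals the residue in $\zeta$, and we push
forward by Claim \ref{claim-integral}, with parameter space $B\times T$. In
(\ref{eq-diagonal-term}) we use the identity
$\pi_*\theta(\eta)=\Res_z(\theta/q_E)$. Letting $k$ grow, we obtain
\begin{equation}
\label{eq-master}
\sum_{r\geq0}\frac{(-1)^{r+1}}{r!}
\Big\langle\alpha\,c_{m-1+i+r}\Res_z\frac{z^jq_E^{(r)}(z)}{q_F(z)}\Big\rangle
=\left\{
\begin{array}{ll}
\displaystyle\Delta^*\alpha\,\Res_z\frac{z^jq'(z)}{q(z)}\cap(b\times[\M]),&i=0,\\[2ex]
0,&i>0,
\end{array}\right.
\end{equation}
where $\langle\beta\rangle:=\int\beta\cap(b\times[\M]\times[\M])$.

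Take $j=0$. The residue of $q_E^{(r)}/q_F$ is $N$ for $r=1$, and zero for $r\geq2$. It
is zero for $r=0$ as well, because neither polynomial has a term of degree $N-1$.
Dividing by $N$, we conclude that
\begin{equation}
\label{eq-first}
\langle\alpha\,c_m\rangle=\Delta^*\alpha\cap(b\times[\M]),\qquad
\langle\alpha\,c_{m+i}\rangle=0\quad\mbox{for }i>0.
\end{equation}
This proves part \ref{item-reproduce}. Now take $i=0$ and any $j$. By (\ref{eq-first}),
the terms with $r\geq2$ in (\ref{eq-master}) vanish, and the term with $r=1$ equals the
right hand side. So the term with $r=0$ vanishes. As $j$ varies, the residue in this
term runs through the coefficients of the series $(q_E-q_F)/q_F$. Since $\alpha$ is
arbitrary, we may multiply by $q_F$ and get
\begin{equation}
\label{eq-second}
\langle\alpha\,c_{m-1}\,(q_E-q_F)\rangle=0.
\end{equation}

\medskip
Proof of parts \ref{item-support} and \ref{item-vanish}:
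Introduce a third copy of $\M$, with universal sheaf $G$. Part \ref{item-reproduce},
with $E$ regarded as a parameter, gives for every $\beta\in A^*(B\times\M\times\M)$
\begin{equation}
\label{eq-test}
\beta(E,G)\cap(b\times[\M]^2)=\int_F c_m(G,F)\,\beta(E,F)\cap(b\times[\M]^3).
\end{equation}
Now regard $G$ as the parameter. By (\ref{eq-first}), the right hand side vanishes if
$\beta=\alpha c_m$ with $\Delta^*\alpha=0$, or if $\beta=c_i$ with $i>m$.

It remains to show that $\epsilon:=c_{m-1}\cap[\M]^2$ is zero. This class does not depend
on the framing. Equations (\ref{eq-second}) and (\ref{eq-test}) yield
$(q_E-q_F)\cap(b\times\epsilon)=0$ for every framing. From now on $V$, $u$ and $c_m$ refer
again to $H^{-n}$, while $V^W$ and $u^W$ refer to $W$. Let
$\Lambda(B)\subset A^*(B\times\M)$ be the graded subring of classes $\beta$ such that
$(\beta_E-\beta_F)\cap(b\times\epsilon)=0$ for all $b$. It contains $A^*(B)$, and we have
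just seen that it contains $ch(V^W)e^{-u^W}$.

Apply this to the framing $W\oplus(H^{-n}\boxtimes\OO(1))$ over $B\times\PP^1$, and to its
two summands. Comparing the terms of degree two, we find that $(u^W-u+pt)^2$ belongs to
$\Lambda(B\times\PP^1)$. Pushing forward along $\PP^1$ gives $u^W-u\in\Lambda(B)$. Hence
$ch(V^W)e^{-u}\in\Lambda(B)$. Framings span $K^0(B\times S)$, because $1-[H^{-1}]$ is
nilpotent. So $\Lambda(B)$ contains $ch(\RH(G,\E))e^{-u}$ for every perfect complex $G$ on
$B\times S$.

Take $B=T$ and let $G$ be its universal sheaf. We see that $c_m(G,F)$ may be replaced by
$c_m(G,E)$ in (\ref{eq-test}), when $\beta=c_{m-1}$. Therefore
\[
\epsilon(E,G)=c_m(G,E)\cap\int_Fc_{m-1}(E,F)\cap[\M]^3.
\]
The operator $y\mapsto\int c_{m-1}\cap(y\times[\M])$ sends the class of a subvariety $Y$ of
$T$ to a class coming from $A_{\dim Y+1}(Y)=0$. Hence $\epsilon=0$.

Finally, the classes $\alpha$ and $\beta$ entered the proofs of Claim
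\ref{claim-integral} and of parts \ref{item-reproduce} and \ref{item-support} only through
cap product with localization identities between cycles. We may first map these identities
to equivariant Borel--Moore homology, and then cap with cohomology classes. This proves the
last assertion of the Theorem.
\EndProof

\section{Generators for all cycles}
\label{sec-generators}

Let $v=w_1+\cdots+w_r$ be a decomposition into Mukai vectors of non-zero objects of $\A$.
Let $Fl$ be the stack of sheaves in $\MM_v$ with an increasing filtration whose successive
quotients $G_1,\dots,G_r$ lie in $\MM_{w_1},\dots,\MM_{w_r}$. The map $Fl\to\MM_v$ is
projective. The map $Fl\to\prod\MM_{w_i}$ has a quasi-smooth enhancement, with tangent class
$-\sum_{i<j}\RH(G_j,G_i)$. Virtual pullback followed by push-forward defines the
{\em Hall product}
\[
\mu\ :\ A_*(B\times\MM_{w_1}\times\cdots\times\MM_{w_r})\longrightarrow A_*(B\times\MM_v).
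\]
It is associative, and compatible with the same operation in Borel--Moore homology
\cite{KV,Kh}. For $r=1$ it is the identity.

A cycle class on $B\times\prod\MM_{w_i}$ is {\em tautological}, if it is a linear combination
of classes
\[
pr_*\Big(\prod_{j=1}^l ch_{a_j}(\E_j)\cap
\big(z\times[\MM_{w_1}]\times\cdots\times[\MM_{w_r}]\big)\Big),
\qquad z\in A_*(B\times S^l).
\]
Here $\E_j$ is the universal sheaf of one of the stacks, on the $j$-th copy of $S$, and $pr$
is the projection along $S^l$. Tautological classes on $B\times\MM_v$ are primitive, by Claim
\ref{claim-primitive}.

Let $\widehat R_v\subset H_*^{BM}(\MM_v)$ be the space obtained by capping $[\MM_v]$ with
polynomials in the K\"unneth factors of $ch(\E)$. Corollary \ref{cor-ring} gives
$\widehat R_v=R_v[u]$. Equivalently, $\widehat R_v$ is spanned by the K\"unneth factors of
tautological classes on $B\times\MM_v$, as $B$ ranges over smooth projective varieties.

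\begin{thm}
\label{thm-generators}
Let $v$ and $H$ be arbitrary.
\begin{enumerate}
\item
\label{item-primitive}
A class in $A_*(B\times\MM_v)$ is tautological if and only if it is primitive.
\item
\label{item-chow}
The group $A_*(B\times\MM_v)$ is spanned by the classes $\mu(y)$, with $y$ tautological.
\item
\label{item-homology}
The group $H^{BM}_*(\MM_v)$ is the sum of the subspaces
$\mu(\widehat R_{w_1}\otimes\cdots\otimes\widehat R_{w_r})$.
\end{enumerate}
\end{thm}

\Proof
Let $x\in A_*(B\times\MM_v)$. Push $f^!x$ forward to $B\times T$ and take the residue, which
is zero. The term (\ref{eq-diagonal-term}) contributes $(-1)^NNx_T$. The contribution of
(\ref{eq-chern-term}) is the pullback of a tautological class, by
Grothendieck--Riemann--Roch. If $x$ is primitive there are no other terms, and part
\ref{item-primitive} follows by taking $k$ large.

In general, consider a mixed component $Z_c$. It is the product of $P(W,v_2)$ with the scheme
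of exact sequences $0\to E_2\to E\to F_1\to0$, where $E\in T$ and $F_1\in\MM_{v_1}$. The fixed
part of (\ref{eq-tangent}) is
\[
\big(T_{T/\MM}-\RH(F_1,E_2)\big)+\big(\OO-\RH(E_2,E_2)\big)+V_{F_2}.
\]
The three summands are the virtual tangent classes of the three maps
\[
Z_c\longrightarrow P(W,v_2)\times\MM_{v_2}\times\MM_{v_1}
\longrightarrow P(W,v_2)\times\MM_{v_1}\longrightarrow B\times\MM_c,
\]
where the first records $E_2$ and $F_1$, and the second forgets $E_2$. By (V1), $f_c^!$ is the
composition of the three pullbacks. The K-theory class $\nu_f$ is a pullback along the first
map, since $[E]=[E_2]+[F_1]$. Claim \ref{claim-localize} now shows that the contribution of
$Z_c$ is the pullback to $B\times T$ of a class $\mu(y)$, with
$y\in A_*(B\times\MM_{v_2}\times\MM_{v_1})$.

So $x$ is the sum of a tautological class and of such Hall products. Part \ref{item-chow}
follows by induction on the multiplicity of $v$. The induction hypothesis is applied to each of
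the two factors in turn, with the other one included among the parameters.

For part \ref{item-homology} we use that the mixed Hodge structure on $H_*^{BM}(\MM_v)$ is pure
(\cite{D} Theorem A). Fix a degree, and take $k$ so large that the pullback to $T$ is an
isomorphism in this degree. Let $Y\to T$ be a projective resolution of $T_{red}$, and let $B$ be
a smooth projective compactification of $Y$. The image of
$H_*(B)\to H_*^{BM}(Y)\to H_*^{BM}(T)$ is the part of lowest weight (\cite{Ja} Section 7), so it
is everything in our degree. This image is spanned by the K\"unneth factors of the graph of
$Y\to T$, which is closed in $B\times T$. Lift the class of the graph to $A_*(B\times\MM_v)$ and
apply part \ref{item-chow}.
\EndProof

\section{BPS cohomology}
\label{sec-bps}

Set $\HH:=\bigoplus_vH_*^{BM}(\MM_v)$, summing over the Mukai vectors of objects of $\A$. Choose
an integral bilinear form $\kappa$ with $\kappa(v,w)+\kappa(w,v)=\chi(v,w)$. We make $\HH$ a
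superalgebra using the Hall product multiplied by $(-1)^{\kappa(v,w)}$. Each assertion below
involves finitely many Mukai vectors at a time, so a single $n$ can be used to define $u$.

Let $\K_v$ be the direct image to $M_v$ of the dualizing complex of $\MM_v$, shifted by
$[\chi(v,v)]$. Its cohomology is $H_*^{BM}(\MM_v)$. Write $\boxdot$ for the exterior product
followed by push-forward along the finite direct sum map $M_v\times M_w\to M_{v+w}$. We recall the
following from \cite{D} and from Section 1 of \cite{DHS}.
\begin{enumerate}
\item[(B1)]
The complexes $\K_v$ lie in perverse degrees $\geq0$, and ${}^p{\mathcal H}^0(\K_v)$ is semisimple.
\item[(B2)]
The algebra $\bigoplus{}^p{\mathcal H}^0(\K_v)$ is generated by subsheaves $\G$ of two kinds. Those
of the first kind are the intersection complexes $IC(M_w)$, for $w$ in a certain set $\Sigma$.
Stable sheaves are dense in these $M_w$. Those of the second kind are the direct images of
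$IC(M_w)$ under $G\mapsto G^{\oplus l}$, for $l\geq2$ and $w\in\Sigma$ with $\chi(w,w)=0$.
\item[(B3)]
The {\em BPS Lie algebra} ${\mathfrak n}=\bigoplus{\mathfrak n}_v$ is the Lie subalgebra of $\HH$
generated by the spaces $H^*(\G)$. The action of $u$ embeds ${\mathfrak n}[u]$ in $\HH$, and
multiplication induces an isomorphism of vector spaces $\Sym({\mathfrak n}[u])\to\HH$.
\end{enumerate}
The space ${\mathfrak n}_v[u]$ is the affinized BPS cohomology.

\begin{thm}
\label{thm-bps}
The space $\widehat R:=\bigoplus_{v\neq0}\widehat R_v$ is a Lie subalgebra of $\HH$, and $\HH$ is
its enveloping algebra. For every $v$ and $H$, we have the equality
$\widehat R_v={\mathfrak n}_v[u]$ of subspaces of $H_*^{BM}(\MM_v)$.
\end{thm}

Reducing modulo $u$, we get ${\mathfrak n}_v\cong R_v$. So Corollary \ref{cor-ring} applies to the
BPS cohomology, and $\delta$ is its diagonal class. For $v\in\Sigma$, the summand $IH^*(M_v)$ of
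$H_*^{BM}(\MM_v)$ consists of tautological classes. This includes every $v$ with $\chi(v,v)<0$ and
$M_v$ non-empty, if $H$ is generic for $v$.

As in \cite{DHKSV}, the Lie algebra is detected by a cocommutative coproduct. We obtain the
coproduct from the mixed fixed components, in the manner of the vertex coproducts of Joyce and
Liu \cite{J,Li}.

\begin{lemma}
\label{lemma-shuffle}
Let $y$ be a tautological class on $B\times\MM_{w_1}\times\cdots\times\MM_{w_r}$. For any two
framings and any mixed $c=(v_1,v_2)$, we have
\begin{equation}
\label{eq-shuffle}
e\big(\nu_g-\RH(F_2\bt,F_1)\big)\cap(g^*\mu(y))_c
=\sum_I(-1)^{\iota(I)}\,g_c^*(\mu_I\times\mu_{I'})(y_I(t)).
\end{equation}
The sum is over the subsets $I\subset\{1,\dots,r\}$ with $\sum_{i\in I}w_i=v_1$, and $I'$ is the
complement of $I$. The maps $\mu_I$, $\mu_{I'}$ are the Hall products of the indicated factors. The
polynomial $y_I(t)$ is obtained from $y$ by twisting $G_i$ by $\bt$ for all $i\in I'$. Finally,
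$\iota(I)$ is the sum of $\chi(w_i,w_j)$ over the pairs $i<j$ with $i\in I'$ and $j\in I$.
\end{lemma}

\Proof
Both sides commute with proper push-forward in $B$. So we may assume that $B$ is smooth and
$y=\beta\cap([B]\times\prod[\MM_{w_i}])$, for an operational class $\beta$. The scheme
$Y:=Fl\times_{\MM_v}\wt Z$ is projective over $\wt Z$. It has an enhancement which is quasi-smooth over
$B\times\prod\MM_{w_i}^{red}$, and $g^*\mu(y)$ is the push-forward of $\beta\cap[Y]^{vir}$.

Apply (V3) to $Y$. On a fixed component, each $G_i$ is graded with weights $0$ and $1$. The
obstruction sheaf of $Y$ surjects onto $\bigoplus\Ext^2(G_i,G_i)_0$. If both weights occur in some
$G_i$, the component contributes zero, as in Claim \ref{claim-primitive}. Otherwise, let $I$ be the set
of $i$ such that $G_i$ has weight $0$. The corresponding part of the fixed locus is
$(Fl_I\times Fl_{I'})\times_{\MM_c}\wt Z_c$, and the fixed part of the tangent class is the one which
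defines $g_c^*(\mu_I\times\mu_{I'})$.

The moving part is $\nu_g-\sum\RH(G_j,G_i)$, summed over the pairs $i<j$ of different weights. It
differs from $\nu_g-\RH(F_2\bt,F_1)$ in that the terms with $i\in I'$ and $j\in I$ are replaced by their
Serre duals. This multiplies the Euler class by $(-1)^{\iota(I)}$.
\EndProof

\noindent{\bf Proof of Theorem \ref{thm-bps}:}
Take $r=2$ in the Lemma, and let $y^{op}$ be $y$ with its two factors interchanged. The right hand side
of (\ref{eq-shuffle}) cancels for the class $\mu(y)-(-1)^{\chi(w_1,w_2)}\mu(y^{op})$. This class is
therefore primitive, and so it is tautological by Theorem \ref{thm-generators}. Taking K\"unneth
factors, we see that $\widehat R$ is closed under the supercommutator of $\HH$. The homomorphism
$\Phi:U(\widehat R)\to\HH$ is surjective, by Theorem \ref{thm-generators}.

Take $W=\wt W=(H^{-n})^{\oplus k}$. For $x\in H_*^{BM}(\MM_v)$ and mixed $c$, let
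$D_c(x)\in H_*(\wt Z_c)$ be the coefficient of $t^0$ in
\[
(-1)^{\kappa(v_1,v_2)}\,e\big(\nu_g-\RH(F_2\bt,F_1)\big)\cap(g^*x)_c.
\]
Let $\nabla_c$ be the component of weight $c$ of the standard coproduct of $U(\widehat R)$. Take K\"unneth
factors in (\ref{eq-shuffle}). The twist by $\kappa$ absorbs the signs $(-1)^{\iota(I)}$, and we get
\[
D_c\circ\Phi=g_c^*\circ(\Phi\otimes\Phi)\circ\nabla_c.
\]
The scheme $\wt Z_c$ is open in a vector bundle over $\MM_c$, and the codimension of its complement in
each fiber tends to infinity with $k$. So $g_c^*$ is injective in a given degree for large $k$.

Assume, by induction, that $\Phi$ is injective in all weights of smaller multiplicity than $v$. Let
$a\in U(\widehat R)$ have weight $v$, and suppose that $D_c\Phi(a)=0$ for all mixed $c$ and large $k$. Then
$a$ is primitive for the coproduct of $U(\widehat R)$, hence lies in $\widehat R_v$. In particular, $\Phi$ is
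injective in weight $v$. So $\Phi$ is an isomorphism, and every class killed by all the $D_c$ belongs to
$\widehat R$.

We claim that $D_c$ kills $H^*(\G)$, for each generator $\G$ on $M_v$ in (B2). Pullback by $g$ maps $\G$ to
a shift of the direct image, on $M_v$, of the equivariant dualizing complex of $\wt Z$. The corresponding
complex for the complement of the fixed locus is bounded, since the stabilizers there are finite. After
multiplication by a high power of $t$, our morphism therefore lifts to the complex for the fixed locus.
Now multiply by the Euler class and extract the coefficient of the appropriate power of $t$. We see that
the restriction of $D_c$ to $H^*(\G)$ is induced by a morphism $\G\to{\mathcal L}$, where ${\mathcal L}$ is a
shift of the direct image of the dualizing complex of $\wt Z_c$.

Since $\chi(v,v)=\chi(v_1,v_1)+\chi(v_2,v_2)+2\chi(v_1,v_2)$, this shift is the one for which $g_c^*$ is a
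morphism $\K_{v_1}\boxdot\K_{v_2}\to{\mathcal L}$ of degree zero. The cone of the latter lies in arbitrarily
high degrees as $k$ grows. By (B1), it suffices to show that every morphism
\[
\G\longrightarrow{}^p{\mathcal H}^0(\K_{v_1})\boxdot{}^p{\mathcal H}^0(\K_{v_2})
\]
is zero. If $\G$ is of the first kind, this holds because the target vanishes on the stable locus. If $\G$ is
of the second kind, its support has dimension two, and its general point is $G^{\oplus l}$ with $G$ stable
of isotropic class $w$. Near this point, the target is a quotient of a sum of $\boxdot$-products of at least
two generators, whose Mukai vectors are multiples of $w$. Each of these generators has support of pure
dimension two. So the simple summands of the target near this point have supports of dimension at least
four, and the morphism is again zero.

Thus $\widehat R$ contains the generators of ${\mathfrak n}$. It is a Lie subalgebra and is stable under $u$,
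so it contains ${\mathfrak n}[u]$. Both $\Sym({\mathfrak n}[u])$ and $\Sym(\widehat R)$ map isomorphically onto
$\HH$, by (B3) and by the Poincar\'e--Birkhoff--Witt theorem. Hence $\widehat R={\mathfrak n}[u]$.
\EndProof

\end{document}
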